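\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{examples}[thm]{Examples}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Y}{\mathrm Y}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Th}{\Theta}
\newcommand{\bi}{\bar\imath}
\newcommand{\bj}{\bar\jmath}
\newcommand{\nb}{\mathbf n}
\newcommand{\kb}{\mathbf k}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
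\newcommand{\ol}{\overline}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\Large\bf Irreducible characters of super Yangians\\ and quiver Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We calculate the characters of all irreducible highest weight representations with
finite-dimensional weight spaces for the Yangians defined by arbitrary rational bond factors.
This class contains $\Y(\gl_{m|n})$ with any parity sequence, the Drinfeld Yangians of all
symmetrizable Kac--Moody superalgebras, including $F(4)$ and $G(3)$, the quiver Yangians, and
their shifted versions. Each multiplicity is expressed through the equivariant local
$h$-polynomial of an oriented graph. We prove that the resulting graded characters multiply
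with positive structure constants and obey a Kazhdan--Lusztig rule.
\end{abstract}

\section{Introduction}\label{sec:int}

The {\em super Yangians} quantize the current algebras of Lie superalgebras. The first of them,
$\Y(\gl_{m|n})$, was constructed by Nazarov~\cite{naz}. In the presentations of Drinfeld type
\cite{dr,gow,mo2,pe,ts}, the action of the Cartan currents on the other generators is governed
by a matrix of rational functions, called the {\em bond factors}. More general bond factors
give the {\em quiver Yangians} of Li and Yamazaki~\cite{ly} and their shifted
versions~\cite{gly}. These include the affine super Yangians and the algebras attached to toric
Calabi--Yau threefolds.

Zhang~\cite{zh} classified the finite-dimensional irreducible $\Y(\gl_{m|n})$-modules for the
standard parity sequence. Molev~\cite{mo} reached the other parity sequences by means of
{\em odd reflections}; see also \cite{lu}. The same tool has led to the classification in the
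orthosymplectic case, completed by Huang and Lu~\cite{hl}. An odd reflection locates one
extremal vector of an irreducible module and finds its eigenvalues. The larger problem is to
find all eigenvalues of the Cartan currents with their multiplicities, that is, the
{\em character} (or {\em $q$-character}) in the sense of \cite{kn} and \cite{fr}.

For the simply laced Lie algebras this problem was solved by Nakajima~\cite{na} through an
algorithm of Kazhdan--Lusztig type. Hernandez~\cite{he} conjectured a similar answer for the
other simple Lie algebras; see \cite{fhoo} for a proof in type $B$. Shifted algebras were
studied with the help of Coulomb branches in \cite{ktwwy} and \cite{vv2}. For superalgebras and
quivers, the formulas that we know from the literature concern special families, such as skew
representations~\cite{lm}, crystal representations~\cite{gly,ly} and individual modules of
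exceptional types~\cite{dm}.

In this paper we solve the character problem for arbitrary bond factors and arbitrary rational
highest weights. The generalized eigenspaces $L(\la)_{\nb}$ of an irreducible module $L(\la)$
are labelled by configurations $\nb$ of coloured points in $\CC$. The zeros and poles of $\la$
and of the bond factors turn such a configuration into an oriented graph $\Ga$ with an action
of a product $W$ of symmetric groups. Theorem~\ref{thm:mult} states that
\[
\dim L(\la)_{\nb}=\frac{1}{|W|}\sum_{w\in W}\ve(w)\,\ell_\Ga(w;1).
\]
Here $\ve$ is a linear character of $W$, equal to the sign character in the standard examples,
and the polynomials $\ell_\Ga(w;q)$ are given by a combinatorial recursion on graphs
(Proposition~\ref{prop:rec}). The formula is the same for all types, Borel subalgebras and
shifts. Keeping the variable $q$, we get graded characters. They multiply with positive
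structure constants (Theorem~\ref{thm:prod}), and a Kazhdan--Lusztig rule recovers all of them
from one series for each simple root (Corollary~\ref{cor:kl}). As in the classical theory, the
answers are recursive.

The proof starts from the residue formula for the contravariant form and its decomposition over
configurations. For quantum loop algebras this description is due to Negu\c t~\cite{ne}; see
also \cite{nw} for its use in folding and \cite{ne2} for a relation with the critical
$K$-theory of quiver moduli. Our main observation is that, once the points of a configuration
are labelled, the form becomes the intersection form of a smooth toric variety, with no
potential involved. Its rank is then controlled by the decomposition theorem. Without the group
action, this last step belongs to the theory of local $h$-polynomials of Stanley~\cite{st}; see
\cite{cmm}. The recursion resembles the Coulomb branch formula of \cite{mps}. For positivity we
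use Braden's theorem~\cite{br}, following the pattern of \cite{bm} and \cite{vv}. The form of
Corollary~\ref{cor:kl} is that of the triangular bases of quantum cluster algebras
\cite{bz,kq,qi}.

The results also hold for quantum loop algebras and superalgebras; see Remark~\ref{rem:trig}.

\section{Definitions and highest weight representations}\label{sec:def}

Let $I$ be a finite set whose elements $i$ carry parities $\bi\in\{0,1\}$, and let $\alpha_i$
be the basis vectors of $\ZZ^I$. Fix nonzero rational functions $\vp_{ij}(u)$, the
{\em bond factors}, such that
\[
\vp_{ij}(u)\,\vp_{ji}(-u)=1,\qquad i,j\in I.
\]
Then $\ve_i=(-1)^{\bi}\vp_{ii}(0)$ equals $1$ or $-1$. We expand rational functions of $u$ at
$u=\infty$ and write $\Res_u$ for the coefficient of $u^{-1}$.

A {\em representation of the Yangian} $\Y(\vp)$ is a graded vector space
$V=\bigoplus_{\nu\in\ZZ^I}V_\nu$ with the following structure. It carries operators $f_i(p)$
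and $e_i(p)$ of degrees $\alpha_i$ and $-\alpha_i$, depending linearly on $p\in\CC[x]$. Each
$V_\nu$ carries series $\psi_i(u)\in({\rm End}\,V_\nu)((u^{-1}))$ whose coefficients commute
pairwise. The relations are
\begin{gather}
\psi_i(u)f_j(p)=f_j\big(p\,\vp_{ij}(u-x)\big)\psi_i(u),\qquad
e_j(p)\,\psi_i(u)=\psi_i(u)\,e_j\big(p\,\vp_{ij}(u-x)\big),\label{psirel}\\[0.3em]
e_i(p)f_j(p')-(-1)^{\bi\bj}f_j(p')\,e_i(p)=\delta_{ij}\Res_u\,p(u)\,p'(u)\,\psi_i(u).
\label{efrel}
\end{gather}
A {\em highest vector} of weight $\la=(\la_i(u))_{i\in I}$ is a nonzero vector $\xi\in V_0$
with $e_i(p)\xi=0$ and $\psi_i(u)\xi=\la_i(u)\xi$, where the $\la_i(u)$ are nonzero series.

The {\em Verma module} $M(\la)$ is the direct sum of copies of $\CC[x_1,\dots,x_N]$, one for
each word $(i_1,\dots,i_N)$ in $I$. The product $P=p_1(x_1)\dots p_N(x_N)$ stands for
$f_{i_N}(p_N)\dots f_{i_1}(p_1)\xi$. The series $\psi_j(u)$ acts on this summand as
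multiplication by $\la_j(u)\prod_a\vp_{ji_a}(u-x_a)$, and
\begin{equation}\label{eact}
e_j(p)P=\sum_{a:\ i_a=j}(-1)^{\bj(\bi_{a+1}+\dots+\bi_N)}
\Res_{x_a}\,p(x_a)\,\la_j(x_a)\prod_{b<a}\vp_{ji_b}(x_a-x_b)\,P,
\end{equation}
where the $a$-th letter is removed from the word. Relations \eqref{psirel} and \eqref{efrel}
follow directly from these formulas. Define a bilinear form on each $M(\la)_\nu$ by
\[
e_{i_1}(p_1)\dots e_{i_N}(p_N)\,Q=\langle P,Q\rangle\,\xi .
\]
The relations allow us to move the operators $e_i(p)$ to the right of all the others. Hence the
right radical of the form is the largest graded submodule not containing $\xi$. The quotient of
$M(\la)$ by this radical is the irreducible module $L(\la)$.

The usual definitions of Yangians contain further relations, such as the Serre relations. We do
not need them: an irreducible highest weight module over any such algebra satisfies
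\eqref{psirel} and \eqref{efrel}, and so it is one of the modules $L(\la)$.

\begin{examples}\label{ex:data}
(i) For a symmetric matrix $[c_{ij}]$ take $\vp_{ij}(u)=(u-c_{ij}/2)/(u+c_{ij}/2)$. Then
\eqref{psirel} and \eqref{efrel} are the Drinfeld relations~\cite{dr}. This covers the Drinfeld
Yangians of symmetrizable Kac--Moody algebras and superalgebras, with any shift. For the
orthosymplectic Yangians see \cite{mo2}.

(ii) Consider $\Y(\gl_{m|n})$ with a parity sequence $\mathfrak s$, in the conventions of
\cite{mo}, and set $s_i=(-1)^{\mathfrak s_i}$. Let $d_i(u)$, $e_i(u)$, $f_i(u)$ be the Gaussian
generators. Up to a sign depending on $i$, let $e_i(x^r)$ and $f_i(x^r)$ be the coefficients of
$u^{-r-1}$ in $e_i(u)$ and $f_i(u)$. By \cite{pe,ts},
\begin{equation}\label{df}
d_i(u)f_j(p)=f_j\Big(p+\frac{s_i(\delta_{i,j+1}-\delta_{ij})}{u-x}\,p\Big)\,d_i(u),
\end{equation}
and \eqref{psirel}, \eqref{efrel} hold with $\psi_i(u)=d_i(u)^{-1}d_{i+1}(u)$, the parities
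$\mathfrak s_i+\mathfrak s_{i+1}\bmod 2$, and
\[
\vp_{ii}(u)=\frac{u+s_{i+1}}{u-s_i},\qquad \vp_{i,i+1}(u)=\frac{u-s_{i+1}}{u},\qquad
\vp_{i+1,i}(u)=\frac{u}{u+s_{i+1}}.
\]
The other bond factors equal $1$. The irreducible module with the highest weight
$(\Lambda_1(u),\dots,\Lambda_{m+n}(u))$ is spanned by the monomials in the $f_i(p)$ applied to
$\xi$, and the radical of the form vanishes in it. It therefore coincides with $L(\la)$ for
$\la_i=\Lambda_{i+1}/\Lambda_i$.

(iii) For a quiver with the vertex set $I$ and complex weights $h_\gamma$ on the arrows, take
$\vp_{ij}(u)=\pm\prod_{\gamma:i\to j}(u+h_\gamma)\big/\prod_{\gamma:j\to i}(u-h_\gamma)$. This
gives the quiver Yangians of \cite{gly,ly}, with the letters $e$ and $f$ interchanged.
\qed
\end{examples}

If some $\la_i(u)$ is not a rational function, then the Hankel form $\Res_u p\,p'\la_i$ has
infinite rank, so that $\dim L(\la)_{\alpha_i}=\infty$. From now on all $\la_i(u)$ are assumed
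to be rational.

A {\em configuration} is a finitely supported function $\nb:I\times\CC\to\ZZ_+$, where $\ZZ_+$
is the set of nonnegative integers. Its degree is $\sum\nb(i,z)\,\alpha_i$. The configurations
of degree $\nu=\sum\nu_i\alpha_i$ label the maximal ideals of the algebra $\Sc_\nu$ of
polynomials in $\nu_i$ variables of each colour $i$, symmetric in each colour. This algebra
acts on $M(\la)_\nu$ by multiplication, the variable $x_a$ having the colour $i_a$. Define the
tuple $\la[\nb]$ by
\[
\la[\nb]_i(u)=\la_i(u)\prod_{j,z}\vp_{ij}(u-z)^{\nb(j,z)}.
\]

\begin{prop}\label{prop:dec}
The space $L(\la)_\nu$ is finite-dimensional and inherits the action of $\Sc_\nu$. Hence it is
the direct sum of the generalized eigenspaces $L(\la)_{\nb}$ of $\Sc_\nu$. The only eigenvalue
of $\psi_i(u)$ on $L(\la)_{\nb}$ is $\la[\nb]_i(u)$.
\end{prop}

\begin{proof}
Let $P$ and $Q$ belong to the summands of the words $(i_1,\dots,i_N)$ and $(j_1,\dots,j_N)$.
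By iterating \eqref{eact} we get
\begin{multline}\label{form}
\langle P,Q\rangle=\pm\sum_{\kappa}\Res_{x_1}\dots\Res_{x_N}\,P(x_1,\dots,x_N)\,
Q(x_{\kappa^{-1}(1)},\dots,x_{\kappa^{-1}(N)})\\
\times\prod_a\la_{i_a}(x_a)
\prod_{a<b,\ \kappa(a)<\kappa(b)}(-1)^{\bi_a\bi_b}\vp_{i_bi_a}(x_b-x_a).
\end{multline}
The sum is over the permutations $\kappa$ with $j_{\kappa(a)}=i_a$, and the overall sign
depends only on $\nu$.

The iterated residue is an integral over a torus $1\ll|x_1|\ll\dots\ll|x_N|$. Evaluate it by
the finite residues, beginning with $x_1$. At each step the poles which depend on the remaining
variables lie outside the contour. The result is a sum over finitely many points
$(z_1,\dots,z_N)$, not depending on $P$ and $Q$. The term of such a point is found by setting
$x_a=z_a+y_a$, expanding in the domain $|y_1|\ll\dots\ll|y_N|\ll1$ and taking the coefficient
of $y_1^{-1}\dots y_N^{-1}$. It involves only jets of $P$ and $Q$ of bounded order, so the form
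has finite rank. By \eqref{form} we have $\langle sP,Q\rangle=\langle P,sQ\rangle$ for
$s\in\Sc_\nu$, so the radical is stable under $\Sc_\nu$. Finally, the coefficients of
$\psi_i(u)$ act as elements of $\Sc_\nu$.
\end{proof}

Let $\langle\ ,\ \rangle_{\nb}$ be the sum of those local terms for which the pairs $(i_a,z_a)$
form the configuration $\nb$. Take $s\in\Sc_\nu$ which agrees to a high order with $1$ at $\nb$
and with $0$ at the other configurations that occur. Then
$\langle P,sQ\rangle=\langle P,Q\rangle_{\nb}$, and therefore
\begin{equation}\label{rank}
\dim L(\la)_{\nb}={\rm rank}\,\langle\ ,\ \rangle_{\nb}.
\end{equation}
These numbers determine the character of $L(\la)$. For $\Y(\gl_{m|n})$, relation \eqref{df}
shows that the $L(\la)_{\nb}$ are exactly the generalized eigenspaces of the series $d_i(u)$.

\section{Toric varieties associated with graphs}\label{sec:tor}

By a {\em graph} we mean a finite oriented graph. Multiple arrows are allowed, and loops are
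excluded unless stated otherwise. For a graph $\Ga$ with the vertex set $V$ and the arrow set
$E$ put
\[
d(\Ga)=|E|-|V|+1.
\]
For $B\subset V$ let $\Ga_B$ be the induced subgraph, and let $e(B)$ be the number of arrows
from $B$ to its complement. For a partition $\Pc$ of $V$, the graph $\Ga/\Pc$ is obtained by
deleting the arrows inside the blocks and shrinking each block to a vertex. A graph is
{\em strongly connected} if every vertex can be reached from every other one by an oriented
path. A {\em rooted graph} has a marked vertex $0$, which its automorphisms must fix. All
cohomology has complex coefficients.

The torus $T=(\CC^\times)^V/\CC^\times$ acts on $\CC^E$ by $x_\gamma\mapsto s_bs_a^{-1}x_\gamma$
for $\gamma:a\to b$. Let $\Xc_\Ga$ be the affine quotient. Its coordinate ring is generated by
the products of coordinates along the oriented cycles. The {\em support} of $x\in\CC^E$ is the
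graph on $V$ formed by the arrows with $x_\gamma\ne0$. The points of $\Xc_\Ga$ correspond to
the closed orbits, which are those where all connected components of the support are strongly
connected. Dilations contract $\Xc_\Ga$ to the image $o$ of the zero vector. We will use the
{\em contraction principle}: if an action of $\CC^\times$ contracts an affine variety to its
fixed locus, then restriction to this locus preserves the cohomology of equivariant complexes;
see \cite{br}.

Now let $\Ga$ be rooted, and identify $T$ with $(\CC^\times)^S$, where $S=V\setminus\{0\}$. The
torus acts freely on the open set of those $x$ in whose support all vertices can be reached
from $0$. The quotient $\Mc_\Ga$ is a moduli space of stable quiver representations~\cite{ki}.
It is either empty or smooth of dimension $d(\Ga)$, and the natural map
$\pi:\Mc_\Ga\to\Xc_\Ga$ is projective. Set
\[
H(\Ga)=H^*(\Mc_\Ga),\qquad K(\Ga)={\rm Im}\big(H^*_c(\Mc_\Ga)\to H^*(\Mc_\Ga)\big).
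\]
The coordinate characters of $T$ define classes $y_a\in H^2(\Mc_\Ga)$ for $a\in S$, and we put
$y_0=0$. For $\gamma:a\to b$ the coordinate $x_\gamma$ is a section of a line bundle with the
Chern class $y_\gamma=y_b-y_a$.

Let $\si$ be a total order on $S$, extended to $V$ so that $0$ is the least element. Denote by
$\Pi^+_\si$ and $\Pi^-_\si$ the products of the linear forms $y_\gamma$ over the increasing and
the decreasing arrows, respectively. Let $\Res^\si$ be the coefficient of
$\prod_{a\in S}y_a^{-1}$ in the expansion in the domain where $|y_a|\ll|y_b|$ for $a<_\si b$.

\begin{lem}\label{lem:coh}
Let $\Ga$ be a rooted graph.
\begin{enumerate}
\item The space $H(\Ga)$ is concentrated in even degrees.
\item A polynomial $R\in\CC[y]$ vanishes in $H(\Ga)$ if and only if $\Res^\si PR/\Pi^+_\si=0$
for all orders $\si$ and all $P\in\CC[y]$.
\item The space $K(\Ga)$ is spanned by the classes $Q\,\Pi^-_\tau$, where $Q\in\CC[y]$ and
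$\tau$ is an order. It coincides with the image of the cohomology with supports in
$\pi^{-1}(o)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Mc_\si\subset\Mc_\Ga$ be the zero locus of the coordinates of the decreasing arrows. It
is cut out transversally, so its class is $\Pi^-_\si$. By adding the vertices in the order
$\si$ we present $\Mc_\si$ as a tower of projective bundles. Hence its cohomology is generated
by the $y_a$, and the projective bundle formula gives
\[
\int_{\Mc_\si}P=\Res^\si P/\Pi^+_\si .
\]
If some vertex of $S$ receives no increasing arrow, then $\Mc_\si$ is empty and both sides are
zero.

The fibre $\pi^{-1}(o)$ consists of the points whose support has no oriented cycles, so it is
the union of the $\Mc_\si$. By the contraction principle, $H^k(\Mc_\Ga)=H^k(\pi^{-1}(o))$.
Since $\Mc_\Ga$ is smooth and the fibre is projective, this space is pure of weight $k$. By
\cite[Prop.~8.2.5]{de}, the kernel of the map $H^k(\pi^{-1}(o))\to\bigoplus_\si H^k(\Mc_\si)$
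is the part of weights less than $k$. So the restriction
$H(\Ga)\to\bigoplus_\si H^*(\Mc_\si)$ is injective. This gives Part~1, and Part~2 follows by
Poincar\'e duality on $\Mc_\si$. Dually, the images of the Gysin maps
$H^*(\Mc_\si)\to H^*_c(\Mc_\Ga)$ span the target. These maps factor through the cohomology with
supports in $\pi^{-1}(o)$, which proves Part~3.
\end{proof}

Call a partition $\Pc$ {\em admissible} if $\Ga_B$ is strongly connected for all $B\in\Pc$. The
closed orbits whose supports have the components $B\in\Pc$ form a stratum $\Xc_\Pc$ of
$\Xc_\Ga$, with the closure $\ol\Xc_\Pc=\prod_{B\in\Pc}\Xc_{\Ga_B}$. Consider the coordinates
of the arrows inside the blocks, and let $\Omega_\Pc$ be the open set of their values for which
the support is strongly connected on every block. Let $T_\Pc\subset T$ be the subtorus of
elements constant on the blocks. It is the torus of $\Ga/\Pc$, and $T/T_\Pc$ acts freely on
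$\Omega_\Pc$ with the quotient $\Xc_\Pc$.

The preimage of $\Omega_\Pc$ in $\CC^E$ is a union of nonvanishing loci of invariant monomials.
Taking its quotient first by $T_\Pc$ and then by $T/T_\Pc$, we get a map
\begin{equation}\label{slice}
\rho_\Pc:\Omega_\Pc\times\Xc_{\Ga/\Pc}\to\Xc_\Ga
\end{equation}
which is a principal $T/T_\Pc$-bundle over an open neighbourhood of $\Xc_\Pc$. The preimage of
$\Xc_\Pc$ is $\Omega_\Pc\times\{o\}$. If $\Ga$ is rooted, then over $\Omega_\Pc$ reachability
from the root can be tested in $\Ga/\Pc$. So the pullback of $\Mc_\Ga$ under $\rho_\Pc$ is
$\Omega_\Pc\times\Mc_{\Ga/\Pc}$. These constructions commute with the automorphisms of $\Ga$
preserving $\Pc$, and they remain valid when $\Ga$ has loops.

Call a complex {\em split} if it is a direct sum of shifted intersection complexes of local
systems on irreducible subvarieties. For a split complex $\Fc$ on $\Xc_\Ga$ let $\sk\Fc$ be the
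image of the natural map from its costalk cohomology at $o$ to its stalk cohomology at $o$.
By the support conditions, this is the graded multiplicity space of the skyscraper sheaf at
$o$. Write $\gr\Fc=\bigoplus_k{}^p\mathcal H^k(\Fc)[-k]$. We normalize $\IC(Z)$ to be the
constant sheaf in degree $0$ on the smooth locus of $Z$.

\begin{lem}\label{lem:split}
Let $\Fc$ be a split complex on $\Xc_\Ga$, equivariant for a group $W$ of automorphisms of
$\Ga$. Suppose that for every admissible $\Pc$ we have
$\rho_\Pc^*\Fc\cong\CC\boxtimes\Fc_\Pc$ with $\Fc_\Pc$ split, compatibly with the stabilizer of
$\Pc$. Then there is a $W$-equivariant isomorphism
\[
\gr\Fc\cong\bigoplus_{\Pc}\IC(\ol\Xc_\Pc)\ot\sk\Fc_\Pc .
\]
Moreover, for any $W$-stable closed subset $Z$, the graded $W$-modules $H^*_Z(\Fc)$ and
$H^*_Z(\gr\Fc)$ are isomorphic.
\end{lem}

\begin{proof}
Each perverse cohomology sheaf has a canonical decomposition by supports, and $W$ permutes its
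summands. Take a summand, and let $\Xc_\Pc$ contain the generic point of its support. The map
$\rho_\Pc$ is smooth, and all supports occurring in $\CC\boxtimes\Fc_\Pc$ have the form
$\Omega_\Pc\times Z'$. So $Z'=\{o\}$ for our summand, and its support is $\ol\Xc_\Pc$. The
corresponding local systems pull back to the constant system on $\Omega_\Pc$ with the fibre
$\sk\Fc_\Pc$. Since $\Omega_\Pc\to\Xc_\Pc$ is a bundle with connected fibres, they are
constant, and their space of sections is $\sk\Fc_\Pc$ as a module over the stabilizer. The last
claim holds because the perverse spectral sequence of a split complex degenerates and $W$ is
finite.
\end{proof}

If $\Ga$ is strongly connected, then $\dim\Xc_\Ga=d(\Ga)$, and we let $G(\Ga)$ be the
intersection cohomology of $\Xc_\Ga$. Otherwise we set $G(\Ga)=0$. In the first case $G(\Ga)$
is the stalk of $\IC(\Xc_\Ga)$ at $o$, by the contraction principle. Hence it vanishes in
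degrees $\geqslant d(\Ga)$ when $\Ga$ has more than one vertex.

\begin{prop}\label{prop:decomp}
For a rooted graph $\Ga$ there is an isomorphism of graded ${\rm Aut}\,\Ga$-modules
\begin{equation}\label{HKG}
H(\Ga)\cong\bigoplus_{\Pc}K(\Ga/\Pc)\ot\bigotimes_{B\in\Pc}G(\Ga_B),
\end{equation}
where $\Pc$ runs over all partitions of the vertex set.
\end{prop}

\begin{proof}
The complex $R\pi_*\CC$ is split by the decomposition theorem~\cite{bbd}. It satisfies the
assumption of Lemma~\ref{lem:split}, where $\Fc_\Pc$ is the same complex for $\Ga/\Pc$. By
Part~3 of Lemma~\ref{lem:coh} we have $\sk\Fc_\Pc=K(\Ga/\Pc)$. Thus, even if $\Ga$ has loops,
\begin{equation}\label{sheaf}
\gr R\pi_*\CC\cong\bigoplus_{\Pc\ \text{admissible}}\IC(\ol\Xc_\Pc)\ot K(\Ga/\Pc).
\end{equation}
It remains to take cohomology. The term of the one-block partition shows that the spaces $G$
are even, so no signs appear when the blocks are permuted.
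\end{proof}

For an automorphism $w$ set $h_\Ga(w;q)=\sum_k\tr\big(w,H^{2k}(\Mc_\Ga)\big)\,q^k$. Define
$\ell_\Ga(w;q)$ and $g_\Ga(w;q)$ in the same way from $K(\Ga)$ and $G(\Ga)$; the latter does
not require a root. We call $\ell_\Ga$ the {\em equivariant local $h$-polynomial} of $\Ga$.
The next proposition defines all three polynomials without reference to geometry.

\begin{prop}\label{prop:rec}
The polynomials $h_\Ga$ are determined by the relations
\begin{equation}\label{hrec}
\sum_{A}q^{e(A)}\,h_{\Ga_A}(w;q)\prod_{c\subset A\setminus\{0\}}(1-q^{|c|})=1,
\end{equation}
where $A$ runs over the $w$-stable sets of vertices containing $0$, and $c$ runs over the
cycles of $w$. The polynomials $\ell_\Ga$ and $g_\Ga$ are determined by the following
properties.
\begin{enumerate}
\item For every rooted graph,
\begin{equation}\label{lrec}
h_\Ga(w;q)=\sum_{\Pc:\ w\Pc=\Pc}\ell_{\Ga/\Pc}(w;q)\prod_{B}g_{\Ga_B}(w^{r_B};q^{r_B}),
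\end{equation}
where $B$ runs over representatives of the $w$-orbits of blocks, and $r_B$ is the length of the
orbit.
\item $\ell_\Ga(w;q)=q^{d(\Ga)}\ell_\Ga(w;q^{-1})$.
\item $g_\Ga=1$ if $\Ga$ has one vertex, $g_\Ga=0$ if $\Ga$ is not strongly connected, and
$\deg g_\Ga<d(\Ga)/2$ in the remaining cases.
\end{enumerate}
\end{prop}

\begin{proof}
Stratify $\CC^E$ by the set $A$ of vertices reachable from $0$; cf.~\cite{er}. The stratum has
codimension $e(A)$, and its $T$-equivariant cohomology is $H(\Ga_A)\ot\CC[y_a:a\notin A]$.
These spaces are even, so the Gysin sequences break into short exact sequences. Computing the
trace of $w$ on $H^*_T(\CC^E)=\CC[y]$ gives \eqref{hrec}. Property~1 is the trace of $w$ on
\eqref{HKG}. Property~2 holds because the intersection form on $K(\Ga)$ is nondegenerate and
invariant, and the traces are rational. Property~3 was noted above.

Suppose that $\ell$ is known for rooted graphs with fewer than $N$ non-root vertices, and that
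$g$ is known for graphs with fewer than $N$ vertices. Let $\Delta$ have $N\geqslant2$ vertices.
Form $\Delta^+$ by adding a root with one arrow to each vertex of $\Delta$. Then \eqref{lrec}
determines
\[
R(q)=\ell_{\Delta^+}(w;q)+(1+q+\dots+q^{N-1})\,g_\Delta(w;q).
\]
Since $d(\Delta^+)=d(\Delta)+N-1$, Property~2 gives
\[
R(q)-q^{d(\Delta^+)}R(q^{-1})
=(1+q+\dots+q^{N-1})\big(g_\Delta(w;q)-q^{d(\Delta)}g_\Delta(w;q^{-1})\big),
\]
and Property~3 recovers $g_\Delta$. Next, let $\Ga$ have $N$ non-root vertices. Now
\eqref{lrec} determines $\ell_\Ga+g_\Ga$. Its coefficients in degrees $\geqslant d(\Ga)/2$ are
those of $\ell_\Ga$, and Property~2 gives the others.
\end{proof}

\section{The multiplicity formula}\label{sec:mult}

Given $\la$ and a configuration $\nb$, choose a set $S$ with labels $(i_a,z_a)$, $a\in S$, such
that each pair $(i,z)$ occurs $\nb(i,z)$ times. Define the rooted graph $\Ga(\la,\nb)$ on
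$S\cup\{0\}$ by the following rules, where $a,b\in S$:
\begin{itemize}
\item a pole of order $k$ of $\vp_{i_bi_a}(u)$ at $u=z_b-z_a$ gives $k$ arrows $a\to b$;
\item a pole of order $k$ of $\la_{i_a}(u)$ at $u=z_a$ gives $k$ arrows $0\to a$;
\item a zero of order $k$ of $\la_{i_a}(u)$ at $u=z_a$ gives $k$ arrows $a\to0$.
\end{itemize}
The group $W_{\nb}=\prod_{i,z}\mathfrak S_{\nb(i,z)}$ of label-preserving permutations of $S$
acts on this graph, with parallel arrows numbered $1,\dots,k$. Let $\ve$ be its linear
character taking the value $\ve_i$ on the transpositions in $\mathfrak S_{\nb(i,z)}$. It is the
sign character in Example~\ref{ex:data}\,(ii), and also in Example~\ref{ex:data}\,(i) if
$c_{ii}=0$ exactly for the odd $i$.

\begin{thm}\label{thm:mult}
For any bond factors, any rational highest weight $\la$ and any configuration $\nb$, the
dimension of $L(\la)_{\nb}$ equals the multiplicity of $\ve$ in $K(\Ga)$, where
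$\Ga=\Ga(\la,\nb)$. That is,
\begin{equation}\label{main}
\dim L(\la)_{\nb}=\frac{1}{|W_{\nb}|}\sum_{w\in W_{\nb}}\ve(w)\,\ell_{\Ga}(w;1).
\end{equation}
\end{thm}

\begin{proof}
Write $W=W_{\nb}$. Let $\Tc$ be the direct sum of copies of $\CC[[y_a:a\in S]]$ over the orders
$\si$ on $S$. The group $W$ acts on $\Tc$ by permuting both the orders and the variables. Take
$P\in M(\la)_\nu$, where $\nu$ is the degree of $\nb$, and an order $\si=(a_1<\dots<a_N)$. Let
$P_\si$ be the component of $P$ for the word $(i_{a_1},\dots,i_{a_N})$, evaluated at
$x_r=z_{a_r}+y_{a_r}$. The map $P\mapsto(P_\si)$ takes values in $\Tc^W$. By the Chinese
remainder theorem, it is onto $\Tc^W$ modulo any power of the ideal generated by the $y_a$.

For $a\ne b$ in $S$ put $\Phi_{ba}=(-1)^{\bi_a\bi_b}\vp_{i_bi_a}(z_b-z_a+y_b-y_a)$, and
introduce a $W$-invariant form on $\Tc$ by
\begin{equation}\label{abform}
(P,Q)=\sum_{\si,\tau}\Res^\si\,P_\si\,Q_\tau\prod_{a\in S}\la_{i_a}(z_a+y_a)
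\prod_{a<_\si b,\ a<_\tau b}\Phi_{ba}.
\end{equation}
Each sequence of pairs $(i,z)$ forming $\nb$ arises from $|W|$ orders $\si$. Once $\si$ is
fixed, the permutations $\kappa$ in \eqref{form} correspond to the orders $\tau$. Hence
$\langle P,Q\rangle_{\nb}=\pm|W|^{-1}(P,Q)$. An invariant vector orthogonal to $\Tc^W$ is
orthogonal to $\Tc$. So \eqref{rank} gives
\begin{equation}\label{inv}
\dim L(\la)_{\nb}=\dim\,(\Tc/\mathcal R)^W,
\end{equation}
where $\mathcal R$ is the right radical of \eqref{abform}.

By the definition of the graph,
\[
\Phi_{ba}=U_{ba}\prod_{\gamma:b\to a}y_\gamma\Big/\prod_{\gamma:a\to b}y_\gamma,\qquad
\la_{i_a}(z_a+y_a)=U_a\prod_{\gamma:a\to0}y_\gamma\Big/\prod_{\gamma:0\to a}y_\gamma,
\]
where $U_a$ and $U_{ba}$ are invertible power series with $U_{ab}U_{ba}=1$. Let $U(\si,\tau)$
be the product of the $U_{ba}$ over the pairs with $a<_\si b$ and $a<_\tau b$. Fix an order
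$\si_0$ in which the $W$-orbits are intervals. Considering each pair separately, we find that
\begin{equation}\label{units}
U(\si,\tau)=V_\si\,U(\si_0,\tau),\qquad\text{where}\quad
V_\si=\prod_{a<_\si b,\ b<_{\si_0}a}U_{ba}.
\end{equation}
In the term of \eqref{abform} indexed by $\si$ and $\tau$, the form $y_\gamma$ occurs in the
numerator if $\gamma$ decreases for both orders, and in the denominator if it increases for
both. The resulting fraction equals $\Pi^-_\tau/\Pi^+_\si$. Therefore
\[
(P,Q)=\sum_\si\Res^\si\,\frac{P_\si V_\si\prod_aU_a}{\Pi^+_\si}\ \theta(Q),\qquad
\theta(Q)=\sum_\tau U(\si_0,\tau)\,Q_\tau\,\Pi^-_\tau .
\]
Regard $\theta(Q)$ as an element of $H(\Ga)$. Parts~2 and~3 of Lemma~\ref{lem:coh} show that
$\theta$ has the kernel $\mathcal R$ and the image $K(\Ga)$.

It remains to compare the two actions of $W$. By \eqref{units},
\[
w\,U(\si_0,\tau)=V_{w\si_0}\,U(\si_0,w\tau),\qquad\text{so that}\qquad
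\theta(wQ)=V_{w\si_0}^{-1}\,w\,\theta(Q).
\]
If $a$ and $b$ have the same label $(i,z)$, then $U_{ba}$ has the constant term $\ve_i$. By the
choice of $\si_0$, the constant term of $V_{w\si_0}$ is thus $\ve(w)$. The other terms raise
the degree in $K(\Ga)$ and do not affect traces. Hence the trace of $w$ on $\Tc/\mathcal R$ is
$\ve(w)\,\ell_\Ga(w;1)$, and \eqref{main} follows from \eqref{inv}.
\end{proof}

Define the {\em graded multiplicity} by
\begin{equation}\label{mu}
\mu_{\la,\nb}(t)=\frac{t^{-d(\Ga)}}{|W_{\nb}|}\sum_{w\in W_{\nb}}\ve(w)\,\ell_\Ga(w;t^2),
\qquad\Ga=\Ga(\la,\nb).
\end{equation}
It belongs to $\ZZ_+[t,t^{-1}]$, is invariant under $t\mapsto t^{-1}$ and equals
$\dim L(\la)_{\nb}$ at $t=1$.

\begin{remark}\label{rem:pairs}
The right hand side of \eqref{mu} is unchanged if pairs of arrows $0\to a$, $a\to0$ are added
to $\Ga$ in a $W_{\nb}$-invariant way. Indeed, by Lemma~\ref{lem:coh}, the space $K(\Ga)$ is
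the quotient of $\bigoplus_\tau\CC[y]$ by the right radical of the form
$\sum\Res^\si P_\si Q_\tau\Pi^-_\tau/\Pi^+_\si$. Each added pair multiplies this form by $-1$.
It increases by $2$ both $d(\Ga)$ and the cohomological degrees of all $\Pi^-_\tau$.
\qed
\end{remark}

\begin{example}
For $\Y(\gl_{m|n})$, suppose that all points of $\nb$ have the same odd colour $i$. Since
$\vp_{ii}=1$, the variety $\Mc_\Ga$ is a product of projective spaces or is empty. Hence
$\dim L(\la)_{\nb}=\prod_z\binom{k_z}{\nb(i,z)}$, where $k_z\geqslant0$ is the order of the
pole of $\Lambda_{i+1}/\Lambda_i$ at $z$. The last nonzero space has $\nb(i,z)=k_z$. It is
spanned by the vector which realizes the odd reflection in \cite[Thm~4.4]{mo}.
\qed
\end{example}

\begin{example}
Take $\Y(\gl_{1|2})$ with the parity sequence $101$, and let $\la_1=u/(u+1)$ and
$\la_2=(u+1)(u+2)/u^2$. Let $\nb$ consist of two points $a_1,a_2$ with the label $(2,0)$ and one
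point $b$ with the label $(1,0)$. The graph has double arrows $0\to a_k$ and single arrows
$a_k\to b$ and $b\to0$, so $d(\Ga)=4$. For the transposition $s$, relation \eqref{hrec} gives
\[
h_\Ga(1;q)=(1+q)^3,\qquad h_\Ga(s;q)=(1+q)(1+q^2).
\]
The proper strongly connected blocks with more than one vertex are $\{0,a_1,b\}$ and
$\{0,a_2,b\}$. Each contributes $q$ to \eqref{lrec} for $w=1$, and $s$ interchanges them. Hence
$g_\Ga=1$ and
\[
\ell_\Ga(1;q)=q+3q^2+q^3,\qquad \ell_\Ga(s;q)=q+q^2+q^3,
\]
so that $\mu_{\la,\nb}(t)=1$.
\qed
\end{example}

\begin{example}
Take the Yangian of type $D_4$ with the central node $2$. Let $\la_2=(u+1)/u$ and $\la_i=1$ for
$i\ne2$, and let $\nb$ consist of $a=(2,0)$, $c=(2,1)$ and $b_i=(i,1/2)$ for $i=1,3,4$. The
arrows are $0\to a$, $a\to b_i\to c$ and $c\to a$. Here $d(\Ga)=3$ and $h_\Ga=1+q+q^2$. The
block formed by all non-root vertices contributes $1$ to \eqref{lrec}, and the smaller
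nontrivial blocks contribute $0$. So $\ell_\Ga=q+q^2$ and $\mu_{\la,\nb}(t)=t+t^{-1}$. This is
the known multiplicity in the $t$-analogue of the character of the $29$-dimensional fundamental
module, as defined in \cite{na}.
\qed
\end{example}

\begin{remark}\label{rem:trig}
For quantum loop algebras, $p$ runs over $\CC[x,x^{-1}]$ and the bond factors are
$\vp_{ij}(u/x)$, with $\vp_{ij}(u)\vp_{ji}(u^{-1})=1$. The series $\psi_i(u)$ is replaced by a
pair of series, at $\infty$ and at $0$, and $\Res_u$ by the difference of their coefficients of
$u^{-1}$. A rational highest weight consists of the two expansions of rational functions.
Formula \eqref{form} then holds with $x_b/x_a$ in place of $x_b-x_a$, and it is an integral
over the boundaries of nested annuli. In the local coordinates $x_a=z_a\exp y_a$, each bond
factor is again a unit times a power of $y_b-y_a$. Nothing else about the algebra enters the
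proofs. So Theorem~\ref{thm:mult} and the results below hold for configurations in
$I\times\CC^\times$, with $z_b/z_a$ in place of $z_b-z_a$ and with
$\ve_i=(-1)^{\bi}\vp_{ii}(1)$.
\qed
\end{remark}

\section{Positivity and the Kazhdan--Lusztig rule}\label{sec:kl}

To multiply two characters we need graphs with two roots. Let $\Th$ be a graph with distinct
marked vertices $0'$ and $0''$, which its automorphisms must fix. Identifying them gives a
rooted graph $\ol\Th$, in which the arrows between $0'$ and $0''$ become loops.

Let $s\in\CC^\times$ multiply the coordinates of the arrows leaving $0''$ by $s$, and those of
the arrows entering $0''$ by $s^{-1}$. This defines an action on $\Xc_{\ol\Th}$. The coordinate
ring of this variety is generated by the monomials of the cycles of $\Th$, of the paths from
$0''$ to $0'$ and of the paths from $0'$ to $0''$. Their weights are $0$, $1$ and $-1$,
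respectively. The attracting locus $\Xc^+$ is the zero set of the monomials of the third kind.
The fixed locus $\Xc^0$ is the zero set of those of the second and third kinds. Denote the
inclusions by $\iota:\Xc^0\to\Xc^+$ and $\jmath:\Xc^+\to\Xc_{\ol\Th}$.

Set $\Fc_\Th=\iota^*\jmath^!\IC(\Xc_{\ol\Th})$ if $\ol\Th$ is strongly connected, and
$\Fc_\Th=0$ otherwise. Braden's theorem \cite[Thm~2]{br} states that, for a normal variety with
an action of $\CC^\times$, this hyperbolic localization of the intersection complex is split.
Put
\[
C(\Th)=\sk\Fc_\Th,\qquad G^+(\Th)=H^*(\Xc^0,\Fc_\Th).
\]
When $\ol\Th$ is strongly connected, the contraction principle identifies $G^+(\Th)$ with the
cohomology of $\IC(\Xc_{\ol\Th})$ with supports in $\Xc^+$.

In the next statement $A$ runs over the sets of vertices containing $0'$ but not $0''$, and
$A^c$ is the complement. The set $B$ runs over those containing both marked vertices, and
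$\Th/B$ is the rooted graph obtained by shrinking $B$ to the root.

\begin{prop}\label{prop:two}
There is an isomorphism of graded ${\rm Aut}\,\Th$-modules
\begin{equation}\label{two}
\bigoplus_AK(\Th_A)\ot K(\Th_{A^c})[-2e(A)]\cong\bigoplus_BC(\Th_B)\ot K(\Th/B).
\end{equation}
If $\Th$ has more than two vertices and no oriented path from $0'$ to $0''$, then $C(\Th)$
vanishes in degrees $\geqslant d(\ol\Th)$.
\end{prop}

\begin{proof}
In the second statement we have $\Xc^+=\Xc_{\ol\Th}$. So $C(\Th)$ is a subspace of $G(\ol\Th)$,
and the bound follows.

For the first statement, let $H^+(\Th)$ be the cohomology of $\Mc_{\ol\Th}$ with supports in
$\pi^{-1}(\Xc^+)$. We compute it in two ways. A point lies in $\pi^{-1}(\Xc^+)$ exactly when
the set $A$ of vertices of $\Th$ reachable from $0'$ in its support does not contain $0''$. The
points with a given $A$ form a smooth stratum of codimension $e(A)$. It is a vector bundle over
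$\Mc_{\Th_A}\times\Mc_{\Th_{A^c}}$, whose fibre coordinates correspond to the arrows from $A^c$
to $A$. All these strata have even cohomology. Filtering by $|A|$, we get
\begin{equation}\label{first}
H^+(\Th)\cong\bigoplus_AH(\Th_A)\ot H(\Th_{A^c})[-2e(A)].
\end{equation}
On the other hand, take the cohomology with supports in $\Xc^+$ of \eqref{sheaf} for the graph
$\ol\Th$. This gives
\begin{equation}\label{second}
H^+(\Th)\cong\bigoplus_{\Pc}K(\Th/\Pc)\ot G^+(\Th_{B_0})\ot
\bigotimes_{B\in\Pc,\ B\ne B_0}G(\Th_B),
\end{equation}
summed over the partitions in which $0'$ and $0''$ lie in one block $B_0$.

Call the other partitions {\em separating}. If $R$ assigns graded spaces to graphs with two
roots, functorially in isomorphisms, then set
\[
\widehat R(\Th)=\bigoplus_{\Pc\ \text{separating}}R(\Th/\Pc)\ot\bigotimes_{B\in\Pc}G(\Th_B).
\]
We claim that
\begin{equation}\label{third}
G^+(\Th)\cong\widehat C(\Th).
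\end{equation}
The variety $\Xc_\Th$ is the affine quotient of $\Xc_{\ol\Th}$ by $\CC^\times$. The quotient
map embeds $\Xc^0$ as the union of the strata of separating partitions. So $\Fc_\Th$ can be
regarded as a split complex on $\Xc_\Th$, and $\rho_\Pc^*\Fc_\Th=0$ unless $\Pc$ is separating.
For an admissible separating $\Pc$, the construction of \eqref{slice}, applied with the torus
of $\ol\Th$, gives a smooth map
\[
\Omega_\Pc\times\Xc_{\ol{\Th/\Pc}}\to\Xc_{\ol\Th}
\]
lying over $\rho_\Pc$. Shrinking strongly connected blocks does not affect the existence of
paths. Hence the preimages of $\Xc^+$ and $\Xc^0$ are the products of $\Omega_\Pc$ with the
corresponding loci for $\Th/\Pc$. For the same reason, $\ol\Th$ is strongly connected if and
only if $\ol{\Th/\Pc}$ is. Smooth base change now gives
$\rho_\Pc^*\Fc_\Th\cong\CC\boxtimes\Fc_{\Th/\Pc}$, and \eqref{third} follows from
Lemma~\ref{lem:split}.

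Let $R_1(\Th)$ and $R_2(\Th)$ be the two sides of \eqref{two}. The summands of
$\widehat R_1(\Th)$ are indexed by a set $A$ together with partitions of $A$ and $A^c$. So
\eqref{HKG} and \eqref{first} give $\widehat R_1(\Th)\cong H^+(\Th)$. The summands of
$\widehat R_2(\Th)$ are indexed by a set $B_0$, a separating partition of $B_0$ and a partition
of its complement. So \eqref{third} and \eqref{second} give $\widehat R_2(\Th)\cong H^+(\Th)$.
The partition into single vertices contributes $R_k(\Th)$ to $\widehat R_k(\Th)$, while all
other terms involve graphs with fewer vertices. By induction these terms are isomorphic for
$k=1$ and $k=2$, and cancelling them proves \eqref{two}.
\end{proof}

Set $\ord(\la,\nb)=\sum_{i,z}\nb(i,z)\ord_z\la_i$, where $\ord_z$ is the order of vanishing at
$z$. Consider the symbols $[\la,\nb]$ with the multiplication
\begin{equation}\label{torus}
[\la',\nb']\,[\la'',\nb'']=t^{\,\omega}\,[\la'\la'',\nb'+\nb''],\qquad
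\omega=\ord(\la'',\nb')-\ord(\la'[\nb'],\nb'').
\end{equation}
The exponent is biadditive and skew-symmetric. Hence the symbols span an associative algebra
over $\ZZ[t,t^{-1}]$, with an anti-automorphism which fixes them and inverts $t$. We allow
infinite sums over $\nb$. The {\em graded characters} are
\[
\chi_t(\la,\kb)=\sum_{\nb}\mu_{\la[\kb],\nb}(t)\,[\la,\kb+\nb],\qquad
\chi_t(\la)=\chi_t(\la,0).
\]
Thus $\chi_t(\la,\kb)$ is the graded character of $L(\la[\kb])$, with its highest vector placed
at $\kb$. All these elements are fixed by the anti-automorphism.

\begin{thm}\label{thm:prod}
For any rational highest weights $\la'$ and $\la''$ we have
\begin{equation}\label{prod}
\chi_t(\la')\,\chi_t(\la'')=\chi_t(\la'\la'')+\sum_{\kb\ne0}c_{\kb}(t)\,\chi_t(\la'\la'',\kb),
\qquad c_{\kb}(t)\in\ZZ_+[t,t^{-1}].
\end{equation}
If $\la'$ has no poles in $\CC$, or $\la''$ has no zeros in $\CC$, then all $c_{\kb}(t)$ belong
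to $t^{-1}\ZZ_+[t^{-1}]$. If neither weight has zeros in $\CC$, then all $c_{\kb}(t)$ vanish.
\end{thm}

\begin{proof}
For a configuration $\nb$ let $\Th(\nb)$ be the graph on $S\cup\{0',0''\}$ which restricts to
$\Ga(\la',\nb)$ on $S\cup\{0'\}$ and to $\Ga(\la'',\nb)$ on $S\cup\{0''\}$, with no arrows
between the roots. Let $c_{\nb}(t)$ be the Poincar\'e polynomial of the $\ve$-isotypic
component of $C(\Th(\nb))$, multiplied by $t^{-d}$ with $d=d(\ol{\Th(\nb)})$. Then $c_0(t)=1$.

Apply \eqref{two} to $\Th=\Th(\nb)$, take the Poincar\'e polynomials of the $\ve$-isotypic
components and multiply by $t^{-d}$. The $W_{\nb}$-orbits of the sets $A$ correspond to the
decompositions $\nb=\nb'+\nb''$, and the stabilizers are $W_{\nb'}\times W_{\nb''}$. Counting
the arrows gives
\[
d=d(\Th_A)+d(\Th_{A^c})+e(A)+e(A^c),\qquad e(A)-e(A^c)=\omega,
\]
with $\omega$ as in \eqref{torus}. By Frobenius reciprocity, the left hand side yields
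$\sum t^\omega\mu_{\la',\nb'}(t)\,\mu_{\la'',\nb''}(t)$.

The orbits of the sets $B$ correspond to the configurations $\kb\leqslant\nb$. We have
$\Th_B=\Th(\kb)$ and $d=d(\ol{\Th_B})+d(\Th/B)$. The graph $\Th/B$ differs from
$\Ga((\la'\la'')[\kb],\nb-\kb)$ by pairs of opposite arrows at the root. The group $W_{\kb}$
fixes its vertices, and so acts trivially on $K(\Th/B)$ by Part~3 of Lemma~\ref{lem:coh}. In
view of Remark~\ref{rem:pairs}, the right hand side yields
$\sum c_{\kb}(t)\,\mu_{(\la'\la'')[\kb],\nb-\kb}(t)$. These two sums are the coefficients of
$[\la'\la'',\nb]$ on the two sides of \eqref{prod}.

A path from $0'$ to $0''$ requires both a pole of $\la'$ and a zero of $\la''$. So the second
claim follows from the degree bound in Proposition~\ref{prop:two}. Finally, the
anti-automorphism shows that swapping the factors replaces $c_{\kb}(t)$ by $c_{\kb}(t^{-1})$.
If neither weight has zeros, then both lie in $t^{-1}\ZZ[t^{-1}]$ and hence vanish.
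\end{proof}

By biadditivity of $\omega$, the structure constants of the product
$\chi_t(\la',\kb')\chi_t(\la'',\kb'')$ differ from those of
$\chi_t(\la'[\kb'])\chi_t(\la''[\kb''])$ by a common power of $t$. So they are also positive.
Suppose that the Yangian has a coproduct for which the characters are multiplicative, as is the
case for $\Y(\gl_{m|n})$; see \cite{lu,lm}. Then the numbers $c_{\kb}(1)$ are the
Jordan--H\"older multiplicities of $L(\la')\ot L(\la'')$.

Let $\varpi_{i,z}$ be the highest weight whose $i$-th component is $(u-z)^{-1}$ and whose other
components equal $1$. Any $\la$ can be written as
$\la=\beta\,\varpi_{i_1,z_1}\dots\varpi_{i_r,z_r}$, where $\beta$ is a tuple of polynomials.
Define the corresponding {\em standard character} by
\begin{equation}\label{stand}
[\beta,0]\,\chi_t(\varpi_{i_1,z_1})\dots\chi_t(\varpi_{i_r,z_r})=\sum_{\nb}E_{\nb}(t)\,[\la,\nb].
\end{equation}
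Since $\chi_t(\varpi_{i,z})$ is a translate of $\chi_t(\varpi_{i,0})$, this involves only one
series for each $i\in I$.

\begin{cor}\label{cor:kl}
There exist $P_{\kb}(t)\in t^{-1}\ZZ_+[t^{-1}]$ such that for all $\nb\ne0$
\begin{equation}\label{kl}
\mu_{\la,\nb}(t)+P_{\nb}(t)=E_{\nb}(t)-\sum_{0<\kb<\nb}P_{\kb}(t)\,\mu_{\la[\kb],\nb-\kb}(t).
\end{equation}
Together with the symmetry $\mu_{\la,\nb}(t)=\mu_{\la,\nb}(t^{-1})$, these relations determine
all graded multiplicities and all $P_{\kb}(t)$ from the standard characters.
\end{cor}

\begin{proof}
We have $\chi_t(\beta)=[\beta,0]$, because no arrow leaves the root of $\Ga(\beta,\nb)$. By the
last claim of Theorem~\ref{thm:prod}, the product \eqref{stand} equals
$\chi_t(\beta)\chi_t(\la/\beta)$, and the second claim gives \eqref{kl}. For uniqueness, use
induction on the number of points of $\nb$, for all $\la$ at once. The right hand side of
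\eqref{kl} is then known, and a Laurent polynomial is uniquely the sum of a symmetric one and
an element of $t^{-1}\ZZ[t^{-1}]$.
\end{proof}

At $t=1$, the product \eqref{stand} is the character of the {\em standard module}, obtained
from $L(\la/\beta)$ by replacing $e_i(p)$ and $\psi_i(u)$ with $e_i(\beta_ip)$ and
$\beta_i(u)\psi_i(u)$. So its composition factors are $L(\la)$ and $P_{\kb}(1)$ copies of
$L(\la[\kb])$ for each $\kb\ne0$.

Positivity extends the triangularity to ordered products of other irreducible characters,
including finite-dimensional ones. Say that $\la'$ {\em precedes} $\la''$ if $\nb(i,z)=0$
whenever $L(\la')_{\nb}\ne0$ and $\la''_i(z)=0$. For the Yangians of simple Lie algebras, a
condition of this kind implies the cyclicity of tensor products~\cite{gw}.

\begin{cor}\label{cor:ord}
Suppose that $\la^{(a)}$ precedes $\la^{(b)}$ for all $1\leqslant a<b\leqslant r$, and let
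$\la=\la^{(1)}\dots\la^{(r)}$. Then
\[
\chi_t(\la^{(1)})\dots\chi_t(\la^{(r)})\in\chi_t(\la)+
\sum_{\kb\ne0}t^{-1}\ZZ_+[t^{-1}]\,\chi_t(\la,\kb).
\]
If $\la^{(a)}$ precedes $\la^{(b)}$ for all $a\ne b$, then the product equals $\chi_t(\la)$.
\end{cor}

\begin{proof}
Write $X\leqslant X'$ if $X'-X$ is a combination of graded characters with coefficients in
$\ZZ_+[t,t^{-1}]$. Multiplication by graded characters preserves this relation. Let
$\beta^{(b)}$ be the tuple of numerators of $\la^{(b)}$ in lowest terms, and let $X_b$ be the
product of the first $b$ factors. By \eqref{torus} and the assumption, $\chi_t(\beta^{(b)})$
commutes with $X_{b-1}$. Hence
\[
X_b\leqslant X_{b-1}\,\chi_t(\beta^{(b)})\,\chi_t(\la^{(b)}/\beta^{(b)})
=\chi_t(\beta^{(b)})\,X_{b-1}\,\chi_t(\la^{(b)}/\beta^{(b)}).
\]
By induction, $0\leqslant X_r\leqslant\chi_t(\beta)\chi_t(\la/\beta)$ with
$\beta=\beta^{(1)}\dots\beta^{(r)}$. The first claim now follows from Theorem~\ref{thm:prod}.
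For the second, apply the first to the reversed product and use the anti-automorphism.
\end{proof}

The character of any $L(\la)$ with a rational highest weight can thus be computed as follows,
for $N=1,2,\dots$ in turn:
\begin{itemize}
\item[(i)] list the configurations $\nb$ with $N$ points for which every vertex of
$\Ga(\la,\nb)$ can be reached from the root; they are finite in number, and all others have
multiplicity zero;
\item[(ii)] find $\mu_{\la,\nb}(t)$ from \eqref{mu} and Proposition~\ref{prop:rec}, or do this
only for the weights $\varpi_{i,0}$ and then use \eqref{kl};
\item[(iii)] if all these multiplicities vanish, stop, since the character is then complete.
\end{itemize}
The procedure stops if and only if $L(\la)$ is finite-dimensional.

\begin{thebibliography}{99}
\small

\bibitem{bbd} A. Beilinson, J. Bernstein and P. Deligne, {\it Faisceaux pervers},
Ast\'erisque {\bf 100} (1982).

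\bibitem{bz} A. Berenstein and A. Zelevinsky, {\it Triangular bases in quantum cluster
algebras}, Int. Math. Res. Not. (2014).

\bibitem{br} T. Braden, {\it Hyperbolic localization of intersection cohomology},
Transform. Groups {\bf 8} (2003).

\bibitem{bm} T. Braden and R. MacPherson, {\it Intersection homology of toric varieties and a
conjecture of Kalai}, Comment. Math. Helv. {\bf 74} (1999).

\bibitem{cmm} M. A. de Cataldo, L. Migliorini and M. Musta\c t\u a, {\it The combinatorics and
topology of proper toric maps}, J. Reine Angew. Math. {\bf 744} (2018).

\bibitem{dm} K. Dahiya and E. Mukhin, {\it Intertwiners of representations of exceptional type
quantum affine superalgebras}, arXiv:2607.24379.

\bibitem{de} P. Deligne, {\it Th\'eorie de Hodge III}, Publ. Math. IH\'ES {\bf 44} (1974).

\bibitem{dr} V. G. Drinfeld, {\it A new realization of Yangians and quantized affine algebras},
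Soviet Math. Dokl. {\bf 36} (1988).

\bibitem{er} J. Engel and M. Reineke, {\it Smooth models of quiver moduli},
Math. Z. {\bf 262} (2009).

\bibitem{fr} E. Frenkel and N. Reshetikhin, {\it The $q$-characters of representations of
quantum affine algebras and deformations of $\mathcal W$-algebras},
Contemp. Math. {\bf 248} (1999).

\bibitem{fhoo} R. Fujita, D. Hernandez, S.-j. Oh and H. Oya, {\it Isomorphisms among quantum
Grothendieck rings and propagation of positivity}, J. Reine Angew. Math. {\bf 785} (2022).

\bibitem{gly} D. Galakhov, W. Li and M. Yamazaki, {\it Shifted quiver Yangians and
representations from BPS crystals}, JHEP {\bf 08} (2021), 146.

\bibitem{gw} S. Gautam and C. Wendlandt, {\it Poles of finite-dimensional representations of
Yangians}, Selecta Math. {\bf 29} (2023).

\bibitem{gow} L. Gow, {\it Gauss decomposition of the Yangian $Y(\gl_{m|n})$},
Comm. Math. Phys. {\bf 276} (2007).

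\bibitem{he} D. Hernandez, {\it Algebraic approach to $q,t$-characters},
Adv. Math. {\bf 187} (2004).

\bibitem{hl} B. Huang and K. Lu, {\it Finite-dimensional irreducible representations of the
super Yangians of types B and D}, arXiv:2612.03857.

\bibitem{ktwwy} J. Kamnitzer, P. Tingley, B. Webster, A. Weekes and O. Yacobi, {\it On category
$\mathcal O$ for affine Grassmannian slices and categorified tensor products},
Proc. London Math. Soc. {\bf 119} (2019).

\bibitem{kq} Y. Kimura and F. Qin, {\it Graded quiver varieties, quantum cluster algebras and
dual canonical basis}, Adv. Math. {\bf 262} (2014).

\bibitem{ki} A. D. King, {\it Moduli of representations of finite-dimensional algebras},
Quart. J. Math. {\bf 45} (1994).

\bibitem{kn} H. Knight, {\it Spectra of tensor products of finite dimensional representations
of Yangians}, J. Algebra {\bf 174} (1995).

\bibitem{ly} W. Li and M. Yamazaki, {\it Quiver Yangian from crystal melting},
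JHEP {\bf 11} (2020), 035.

\bibitem{lu} K. Lu, {\it A note on odd reflections of super Yangian and Bethe ansatz},
Lett. Math. Phys. {\bf 112} (2022).

\bibitem{lm} K. Lu and E. Mukhin, {\it Jacobi--Trudi identity and Drinfeld functor for super
Yangian}, Int. Math. Res. Not. (2021).

\bibitem{mps} J. Manschot, B. Pioline and A. Sen, {\it From black holes to quivers},
JHEP {\bf 11} (2012), 023.

\bibitem{mo} A. I. Molev, {\it Odd reflections in the Yangian associated with $\gl(m|n)$},
Lett. Math. Phys. {\bf 112} (2022).

\bibitem{mo2} A. I. Molev, {\it A Drinfeld-type presentation of the orthosymplectic Yangians},
Algebr. Represent. Theory {\bf 27} (2024).

\bibitem{na} H. Nakajima, {\it Quiver varieties and $t$-analogs of $q$-characters of quantum
affine algebras}, Ann. of Math. {\bf 160} (2004).

\bibitem{naz} M. L. Nazarov, {\it Quantum Berezinian and the classical Capelli identity},
Lett. Math. Phys. {\bf 21} (1991).

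\bibitem{ne} A. Negu\c t, {\it Category $\mathcal O$ for quantum loop algebras},
preprint (2025).

\bibitem{ne2} A. Negu\c t, {\it Quiver moduli and quantum loop algebras}, preprint.

\bibitem{nw} A. Negu\c t and K. Wang, {\it Folding shuffle algebras and twisted
$q$-characters}, arXiv:2606.02471.

\bibitem{pe} Y.-N. Peng, {\it Parabolic presentations of the super Yangian $Y(\gl_{M|N})$
associated with arbitrary $01$-sequences}, Comm. Math. Phys. {\bf 346} (2016).

\bibitem{qi} F. Qin, {\it Triangular bases in quantum cluster algebras and monoidal
categorification conjectures}, Duke Math. J. {\bf 166} (2017).

\bibitem{st} R. P. Stanley, {\it Subdivisions and local $h$-vectors},
J. Amer. Math. Soc. {\bf 5} (1992).

\bibitem{ts} A. Tsymbaliuk, {\it Shuffle algebra realizations of type $A$ super Yangians and
quantum affine superalgebras for all Cartan data}, Lett. Math. Phys. {\bf 110} (2020).

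\bibitem{vv} M. Varagnolo and E. Vasserot, {\it Perverse sheaves and quantum Grothendieck
rings}, in: Studies in memory of Issai Schur, Progr. Math. {\bf 210} (2003).

\bibitem{vv2} M. Varagnolo and E. Vasserot, {\it Representations of shifted affine quantum
groups and Coulomb branches}, preprint (2025).

\bibitem{zh} R. B. Zhang, {\it The $gl(M|N)$ super Yangian and its finite-dimensional
representations}, Lett. Math. Phys. {\bf 37} (1996).

\end{thebibliography}

\end{document}
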